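\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Ct}{\mathcal C_{tem}^+}
\newcommand{\Cc}{\mathcal C_c^+}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}

\title{\textbf{Super-Brownian Motion with Singular Drift:\\ An Integral Test for Well-Posedness and Compact Support}}
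\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider nonnegative solutions on the real line of
\[
d_tX_t(x)=\tfrac12\Delta X_t(x)+h(X_t(x))+\sqrt{X_t(x)}\,\dot W(t,x),
\]
with $\dot W$ space-time white noise and $h$ a Borel function with $h(0)\ge0$. We prove weak existence and uniqueness whenever $|h|$ has a nonincreasing majorant $H$ on $(0,\infty)$ with $\int_0^1H(u)u^{2\lambda_0-2}du<\infty$. Here $-\lambda_0\approx-0.888$ is the leading eigenvalue of a killed Ornstein--Uhlenbeck operator. If moreover $h(0)=0$, the solution has the compact support property. This covers every bounded measurable drift, as well as drifts of either sign that blow up at the origin.

The integral test is sharp. For $h(u)=u^{-\beta}\one_{u>0}$ with $0\le\beta<1$, a solution with nonzero compactly supported initial data exists if and only if $\beta<2\lambda_0-1\approx0.776$, although scaling suggests the threshold $\beta=1$.

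Finally, a second sharp integral test decides whether the law of the solution is equivalent or singular to that of super-Brownian motion.
\end{abstract}

\section{Introduction}
In this article, we determine how irregular the drift $h$ in
\begin{equation}\label{eq:spde}
d_tX_t(x)=\frac12\Delta X_t(x)+h(X_t(x))+\sqrt{X_t(x)}\,\dot W(t,x),\quad X_0=f,\ x\in\R,\ t\ge0,
\end{equation}
can be before well-posedness or the compact support property (CSP) is lost. It turns out that no continuity is needed. What matters is the size of $h$ near zero, measured by
\begin{equation}\label{eq:test}
I(H)=\int_0^1H(u)\,u^{\alpha-1}du,\qquad \alpha=2\lambda_0-1\approx0.776,
\end{equation}
where $H$ is a nonincreasing majorant of $|h|$ and $\lambda_0$ is the constant defined in Section~\ref{sec:main}. If $I(H)<\infty$ and $h(0)\ge0$, then \eqref{eq:spde} is weakly well posed, and the CSP holds when $h(0)=0$. If a nonnegative drift with $h(0)=0$ dominates a nonincreasing $H$ with $I(H)=\infty$, then both properties fail.

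The exponent $\alpha$ cannot be found by dimensional analysis. The process $r^{-1}X_{r^2t}(rx)$ solves \eqref{eq:spde} with drift $rh(r\,\cdot)$, so $u^{-\beta}$ looks like a small perturbation on small scales for every $\beta<1$. However, the boundary of the zero set of super-Brownian motion is a fractal of dimension $1-\alpha$. The set $\{0<X_t\le a\}$ accordingly has measure of order $a^\alpha$ rather than $a$, and this determines the threshold.

We first recall what is known about well-posedness. For $h=0$, equation \eqref{eq:spde} describes the density of super-Brownian motion, whose law is determined by the log-Laplace equation; see \cite{Perkins}. The Dawson--Girsanov theorem \cite{Dawson,Perkins} extends this to drifts with $|h(u)|\le C\sqrt u$ and finite initial mass. Mytnik and Weinberger \cite{MW1} went beyond that range by constructing a dual process with jumps. They treat a class of bounded drifts built from Laplace transforms and from a discontinuity at the origin.

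There is a parallel line of work for the Wright--Fisher noise $\sqrt{u(1-u)}$. Barnes, Mytnik and Sun \cite{BMS} used branching-coalescing duals to treat certain non-Lipschitz and discontinuous drifts. Recently, Koskela and Tough \cite{KT} used voting schemes on such duals to cover all Borel drifts with $-Cu\le h(u)\le C(1-u)$. All of these results for irregular drifts rest on a dual process for the equation with drift, and all concern bounded drifts.

The CSP of super-Brownian motion is due to Iscoe \cite{Iscoe}; see also \cite{DIP}, and \cite{MP,Shiga,Krylov} for other noise coefficients. The starting point of the present article is \cite{MW2}. There, Mytnik and Weinberger prove the CSP for $h=b_1\one_{u>0}$, and by comparison for some other bounded drifts for which weak uniqueness is known. They write the solution as a sum of super-Brownian motions with immigration, and bound the positivity set of each summand by means of the very singular solution $V^\infty$ of the log-Laplace equation.

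The constant $\lambda_0$ was introduced by Mueller, Mytnik and Perkins \cite{MMP}. For $h=0$ they showed that $\bbP(0<X_t(x)\le a)$ is of order $a^\alpha$, and they identified the dimension of the boundary of the zero set. Hughes \cite{Hughes} and Hughes and Perkins \cite{HP} constructed and studied a local time on this boundary.

Our proofs use the log-Laplace equation of the process without drift, and no other dual. The central estimate, Lemma~\ref{lem:uniform}, shows that after averaging in space the bound of order $a^\alpha$ holds uniformly over \emph{all} initial conditions. It leads to occupation estimates of Krylov type under an arbitrary adapted drift. We combine these with a three-type coupling, related to the decompositions in \cite{MT,MW2}, to bound the dependence on the initial condition in terms of $H$ alone. This gives uniqueness. For the converse, we show that an integrable nonnegative drift which vanishes on the zero set cannot remove the fractal boundary unless the zero set itself becomes trivial.

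\paragraph{Organization}
Section~\ref{sec:not} fixes notation, and Section~\ref{sec:main} contains the main results.

In Section~\ref{sec:pde}, we prove the estimates for the log-Laplace equation.

In Section~\ref{sec:occ}, we turn them into occupation estimates near the zero set.

In Section~\ref{sec:stab}, we derive stability estimates for Lipschitz drifts with constants that do not involve the Lipschitz constant.

Sections~\ref{sec:wp} and~\ref{sec:csp} contain the proofs of Theorems~\ref{th:wp} and~\ref{th:csp}.

In Section~\ref{sec:sharp}, we prove that the integral test is sharp.

Finally, Section~\ref{sec:gir} is devoted to Theorem~\ref{th:gir}.

\subsection{Notation}\label{sec:not}
\begin{enumerate}
\item $\Ct$ is the space of continuous $f\colon\R\to\R_+$ with $\sup_xe^{-\eps|x|}f(x)<\infty$ for all $\eps>0$, with the topology given by these norms. $\Cc$ is the subset of compactly supported functions.
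\item $\la f,g\ra=\int_\R fg\,dx$. The kernel and the semigroup of $\frac12\Delta$ are $p_t$ and $S_t$.
\item $\rho(x)=1/\cosh x$ and $\|f\|=\la|f|,\rho\ra$. Note that $|\rho'|,|\rho''|\le\rho$ and $S_t\rho\le e^{t/2}\rho$.
\item For $\Psi\colon\Ct\to\R$, $\Lip(\Psi)$ is the Lipschitz constant with respect to $\|\cdot\|$.
\item For $r\in(0,1]$, a \emph{weight at scale $r$} is a function $\phi>0$ with $\phi(x)\le e^{|x-y|/r}\phi(y)$ for all $x,y$.
\item We set $e^{-\infty\cdot u}=\one_{u=0}$. Constants $c,C\in(0,\infty)$ may change from line to line.
\end{enumerate}

\section{Main Results}\label{sec:main}
We begin with the notion of solution. It will be useful to allow general adapted drifts.

\begin{definition}\label{def:sol}
Let $X$ be a continuous adapted $\Ct$-valued process on a filtered probability space satisfying the usual conditions. Let $g$ be a progressively measurable real random field with $\int_0^t\la|g_s|,e^{-\eps|\cdot|}\ra ds<\infty$ almost surely, for all $t,\eps>0$. We call $(X,g)$ a \emph{super-Brownian motion with drift} if, for every $\psi\in\mathcal C_c^\infty(\R)$,
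\[
M_t(\psi)=\la X_t,\psi\ra-\la X_0,\psi\ra-\int_0^t\Big(\frac12\la X_s,\psi''\ra+\la g_s,\psi\ra\Big)ds
\]
is a continuous local martingale with quadratic variation $\int_0^t\la X_s,\psi^2\ra ds$. We call $X$ a \emph{weak solution} to \eqref{eq:spde} if this holds with $g=h(X)$ and $X_0=f$.
\end{definition}

As usual, $M$ is the integral of $\sqrt X$ against a white noise on an enlarged space. For bounded $h$ the definition is equivalent to the mild formulation \cite{Shiga}.

Let $F$ be the unique positive even solution of
\begin{equation}\label{eq:F}
F''+yF'+2F-F^2=0,\qquad \lim_{y\to\infty}y^2F(y)=0;
\end{equation}
see \cite{BPT}. Let $-\lambda_0$ be the largest eigenvalue of $\frac12\partial_y^2-\frac y2\partial_y-F$ on $L^2(e^{-y^2/2}dy)$. By \cite{MMP}, $\lambda_0\in(\frac12,1)$, so $\alpha=2\lambda_0-1\in(0,1)$. The numerical value $\lambda_0\approx0.888$ is reported in \cite{HP}; it is not used in the proofs. Recall $I(H)$ from \eqref{eq:test}.

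\begin{theorem}\label{th:wp}
Let $h\colon\R_+\to\R$ be Borel with $h(0)\ge0$. Suppose that $|h|\le H$ on $(0,\infty)$ for a nonincreasing $H$ with $I(H)<\infty$. Then for every $f\in\Ct$, equation \eqref{eq:spde} has a weak solution, and its law $\bbP_f$ is unique. These laws form a strong Markov family, and the law of $X_t$ depends continuously on $f$. Moreover, for bounded Lipschitz $\Psi$,
\begin{equation}\label{eq:lipthm}
|\E_f\Psi(X_t)-\E_{f'}\Psi(X_t)|\le C^{1+t}\Lip(\Psi)\|f-f'\|,
\end{equation}
where $C$ depends only on $H$ and $h(0)$.
\end{theorem}

For the next theorem, put $R_T=\sup\{|x|\colon X_t(x)>0\text{ for some }t\le T\}$, with $\sup\emptyset=0$.

\begin{theorem}\label{th:csp}
In the setting of Theorem~\ref{th:wp}, let $h(0)=0$ and $f\in\Cc$. For each $T>0$ there is a constant $C_T$, depending only on $T$ and $H$, such that
\[
\bbP_f(R_T>R_0+r)\le C_T\la f,1\ra e^{-r},\qquad r\ge1.
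\]
In particular, $R_T<\infty$ for all $T$ almost surely, that is, the CSP holds.
\end{theorem}

We prove these two theorems in Sections~\ref{sec:wp} and~\ref{sec:csp}. The following result is their converse.

\begin{theorem}\label{th:sharp}
Let $h\colon\R_+\to\R_+$ be Borel with $h(0)=0$. Suppose that $h\ge H$ on $(0,1]$ for a nonincreasing $H\ge0$ with $I(H)=\infty$. Let $f\in\Ct$, $f\ne0$.
\begin{enumerate}
\item[(i)] Every weak solution to \eqref{eq:spde} almost surely satisfies $X_t(x)>0$ for almost all $(t,x)\in\R_+\times\R$. Moreover, $\E\exp(-\la X_1,\rho(\cdot/R)\ra)\le\frac12$ for a constant $R$ that does not depend on $f$.
\item[(ii)] Suppose in addition that $h(u)\le C(1+u^{-\beta})$ for some $\beta\in(0,1)$, and that $f$ vanishes on an open interval. Then \eqref{eq:spde} has no weak solution.
\end{enumerate}
\end{theorem}

Together, the three theorems give the characterization that is the main result of this article.

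\begin{corollary}\label{cor:iff}
Let $h\ge0$ be Borel, nonincreasing on $(0,1]$ and bounded on $[1,\infty)$, with $h(0)=0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\int_0^1h(u)u^{2\lambda_0-2}du<\infty$.
\item[(b)] For every $f\in\Ct$ there is a weak solution, it is unique in law, and the law of $X_1$ depends continuously on $f$.
\item[(c)] For some, equivalently for every, nonzero $f\in\Cc$ there is a weak solution with the CSP.
\end{enumerate}
In particular, let $h(u)=bu^{-\beta}\one_{u>0}$ with $b>0$ and $0\le\beta<1$, and let $f\in\Cc$ be nonzero. Then a weak solution exists if and only if $\beta<2\lambda_0-1$.
\end{corollary}

Theorem~\ref{th:sharp} and Corollary~\ref{cor:iff} are proved in Section~\ref{sec:sharp}.

\begin{rmk}
For $\beta\ge1$, Theorem~\ref{th:sharp} excludes compact support, but we do not decide whether almost everywhere positive solutions exist. The converse also concerns nonnegative drifts only, whereas Theorems~\ref{th:wp} and~\ref{th:csp} allow both signs.
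\end{rmk}

The same estimates show exactly how far the Dawson--Girsanov theorem reaches.

\begin{theorem}\label{th:gir}
Let $h\ge0$ be bounded and Borel with $h(0)=0$, and let $h(u)^2/u$ be nonincreasing on $(0,1]$. Let $f\in\Cc$ be nonzero and $T>0$. The laws on $[0,T]$ of the solutions with drifts $h$ and $0$ are equivalent if $\int_0^1h(u)^2u^{2\lambda_0-3}du<\infty$, and are mutually singular otherwise.
\end{theorem}

For $h(u)=b(u\wedge1)^\beta\one_{u>0}$ with $b>0$ and $0\le\beta\le\frac12$, the laws are therefore equivalent exactly when $\beta>1-\lambda_0\approx0.112$. In particular, the process studied in \cite{MW2} is singular with respect to super-Brownian motion.

\section{The Log-Laplace Equation with Point Mass Initial Data}\label{sec:pde}
For $\lambda\in(0,\infty)$ let $V^\lambda$ solve
\[
\partial_tV=\tfrac12\Delta V-\tfrac12V^2,\qquad V_0=\lambda\delta_0 .
\]
We use the following known facts \cite{BPT,KP,MMP}. We have $V^\lambda_t\le\lambda p_t$, and $V^\lambda$ increases, as $\lambda\uparrow\infty$, to a solution $V^\infty$ on $(0,\infty)\times\R$. Furthermore,
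\begin{equation}\label{eq:scaling}
V^\lambda_t(x)=t^{-1}V_1^{\lambda\sqrt t}(x/\sqrt t),\qquad V_1^\infty=F,\qquad 0<F\le2,\qquad F(y)\sim c_0|y|e^{-y^2/2}\ \text{ as }|y|\to\infty,
\end{equation}
with $c_0>0$. Equation \eqref{eq:F} can be written as $(e^{y^2/2}F')'=-e^{y^2/2}F(2-F)$. Hence $F'\le0$ on $\R_+$, and $F'/F\sim-y$ as $y\to\infty$. Since $V^1_t\le(2\pi t)^{-1/2}$ and this bound is integrable at $t=0$, the Feynman--Kac formula gives
\begin{equation}\label{eq:V1}
cp_1\le V_1^1\le p_1 .
\end{equation}
The constant $\alpha$ enters through the following result of Mueller, Mytnik and Perkins \cite[Theorem 1.5 and Section 4]{MMP}.

\begin{proposition}\label{prop:MMP}
For every $y_0>0$ there are $c,C$ such that $cl^{-\alpha}\le F(y)-V_1^l(y)\le Cl^{-\alpha}$ for all $l\ge1$ and $|y|\le y_0$.
\end{proposition}

We need a version that holds on the whole line.

\begin{lemma}\label{lem:global}
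For all $l\ge1$ and $y\in\R$,
\begin{equation}\label{eq:global}
e^{-Cl^{-\alpha}(1+|y|)}F(y)\le V_1^l(y)\le(1-cl^{-\alpha})F(y).
\end{equation}
\end{lemma}
\begin{proof}
Write $l=e^{\tau/2}$ and $w(\tau,y)=V_1^l(y)/F(y)\in(0,1]$. By \eqref{eq:scaling} and \eqref{eq:F},
\[
\partial_\tau w=\mathcal Lw+\tfrac12Fw(1-w),\qquad \mathcal L=\tfrac12\partial_y^2+\Big(\frac y2+\frac{F'}F\Big)\partial_y .
\]
Since $\alpha<1$, we can fix $y_0\ge1$ such that
\begin{equation}\label{eq:y0}
\frac y2+\frac{F'(y)}{F(y)}\le-\frac{\alpha y}2\quad\text{and}\quad F(y)\le\alpha\qquad\text{for }y\ge y_0 .
\end{equation}
For $|y|\le y_0$ the claim follows from Proposition~\ref{prop:MMP} and \eqref{eq:V1}. By symmetry it remains to consider the region $\{\tau\ge0,\ y\ge y_0\}$.

The function $q=-\log w$ satisfies $\partial_\tau q\le\mathcal Lq$. By \eqref{eq:V1}, also $q(\tau,y)\le q(0,y)\le C+\log y$. By \eqref{eq:y0}, $Ce^{-\alpha\tau/2}y$ is a supersolution of $\partial_\tau=\mathcal L$. For large $C$ it dominates $q$ on the parabolic boundary and, locally uniformly in $\tau$, as $y\to\infty$. The maximum principle gives the first inequality in \eqref{eq:global}.

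By \eqref{eq:y0}, the nonnegative functions $e^{\alpha\tau/2}(1-w)$ and $y$ are also supersolutions. The first is at least some $c>0$ on the parabolic boundary, by Proposition~\ref{prop:MMP} and because $w(0,y)\to0$ as $y\to\infty$. We apply the minimum principle to $e^{\alpha\tau/2}(1-w)+\eps y$ and let $\eps\downarrow0$. This gives the second inequality.
\end{proof}

For a nonnegative function $\mu$ bounded by an element of $\Ct$, and for $t>0$, define
\[
A^\lambda_t(\mu,x)=\la\mu,V^\lambda_t(\cdot-x)\ra,\qquad Q^\lambda_t(\mu,x)=e^{-A^\lambda_t(\mu,x)}-e^{-A^\infty_t(\mu,x)} .
\]
Also put $Q_0^\lambda(\mu,x)=e^{-\lambda\mu(x)}\one_{\mu(x)>0}$. For super-Brownian motion started from $\mu$, $Q^\lambda_t(\mu,x)$ is the expectation of $Q_0^\lambda(X_t,x)$. The constant in the next lemma does not depend on $\mu$, and this is essential in what follows.

\begin{lemma}\label{lem:uniform}
For all $\mu$, all $\lambda,t>0$ and every interval $J$ of length $\sqrt t$,
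\[
\int_JQ^\lambda_t(\mu,x)\,dx\le C\sqrt t\,(\lambda\sqrt t)^{-\alpha}.
\]
\end{lemma}
\begin{proof}
By scaling and translation we may take $t=1$ and $J=[0,1]$. Since $Q\le1$, we may also assume $\lambda\ge1$. Let $\mu_-,\mu_0,\mu_+$ be the restrictions of $\mu$ to $(-\infty,-y_0)$, $[-y_0,y_0+1]$ and $(y_0+1,\infty)$. Both exponentials in $Q$ are products of three factors in $[0,1]$, so $Q(\mu)\le Q(\mu_-)+Q(\mu_0)+Q(\mu_+)$.

For $\mu_0$, \eqref{eq:global} gives $A^\infty-A^\lambda\le C\lambda^{-\alpha}A^\lambda$ on $J$. Hence $Q(\mu_0)\le C\lambda^{-\alpha}A^\lambda e^{-A^\lambda}\le C\lambda^{-\alpha}$.

For $z\ge y_0$ and $\eps>0$, \eqref{eq:y0} gives $F(z+\eps)\le e^{-\eps z/2}F(z)$. Take $\eps=C'\lambda^{-\alpha}$ with $C'$ large. Then \eqref{eq:global} yields $V_1^\lambda(z)\ge F(z+\eps)$ for $z\ge y_0$, and therefore
\[
\int_0^1Q_1^\lambda(\mu_-,x)dx\le\int_0^1\Big(e^{-A_1^\infty(\mu_-,x+\eps)}-e^{-A_1^\infty(\mu_-,x)}\Big)dx\le\eps .
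\]
The term $\mu_+$ is symmetric.
\end{proof}

The functional derivative of $Q^\lambda_t(\mu,x)$ with respect to $\mu(y)$ is
\begin{equation}\label{eq:K}
K^\lambda_t(\mu;x,y)=e^{-A^\infty_t(\mu,x)}(V^\infty_t-V^\lambda_t)(y-x)-Q^\lambda_t(\mu,x)V^\lambda_t(y-x).
\end{equation}

\begin{lemma}\label{lem:weights}
Let $\phi$ be a weight at scale $r$, and let $0<t\le r^2$, $\lambda>0$ and $\mu\in\Ct$. Then
\begin{align}
\la V^\infty_t(y-\cdot),\phi\ra&\le Ct^{-1/2}\phi(y),\label{eq:w1}\\
\la Q^\lambda_t(\mu,\cdot),\phi\ra&\le C\lambda^{-\alpha}\min\big(t^{-\alpha/2}\la1,\phi\ra,\ t^{-\lambda_0}\la\mu,\phi\ra\big),\label{eq:w2}\\
\la|K^\lambda_t(\mu;\cdot,y)|,\phi\ra&\le C\lambda^{-\alpha}t^{-\lambda_0}\phi(y).\label{eq:w3}
\end{align}
If $\mu(y)>0$, then
\begin{equation}\label{eq:w4}
\lim_{t\downarrow0}\ \limsup_{\lambda\to\infty}\ \lambda^\alpha t^{\lambda_0}\la|K^\lambda_t(\mu;\cdot,y)|,\rho\ra=0 .
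\end{equation}
\end{lemma}
\begin{proof}
The bound \eqref{eq:w1} follows from \eqref{eq:scaling}. By \eqref{eq:global}, $F-V_1^l\le Cl^{-\alpha}(1+|y|)F$ for $l\ge1$, and this is trivial for $l<1$. Since $\lambda_0=(1+\alpha)/2$, we obtain
\begin{equation}\label{eq:w5}
\la(V^\infty_t-V^\lambda_t)(y-\cdot),\phi\ra\le C\lambda^{-\alpha}t^{-\lambda_0}\phi(y).
\end{equation}
As $Q\le A^\infty-A^\lambda$, this gives the second bound in \eqref{eq:w2}.

Now cut $\R$ into the intervals $y+\sqrt t\,[j,j+1]$, $j\in\mathbb Z$. On each of them $\phi$ varies by a factor of at most $e$, and $V_t^\infty(y-\cdot)\phi\le Ct^{-1}e^{-|j|}\phi(y)$. Summing Lemma~\ref{lem:uniform} over $j$ gives the first bound in \eqref{eq:w2}. Together with \eqref{eq:w5}, it also gives \eqref{eq:w3}.

For \eqref{eq:w4}, the inequality $a^2-b^2\le2a(a-b)$ shows that $Q(\mu)\le2e^{-A^\lambda(\mu)/2}Q(\mu/2)$. Hence
\[
|K^\lambda_t(\mu;x,y)|\le e^{-A^\lambda_t(\mu,x)/2}\Big[(V^\infty_t-V^\lambda_t)(y-x)+2Q^\lambda_t(\mu/2,x)V^\infty_t(y-x)\Big].
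\]
By the preceding argument, the integral of the bracket against $\rho$ is at most $C\lambda^{-\alpha}t^{-\lambda_0}$. The region $|x-y|>R\sqrt t$ contributes at most $Ce^{-R}\lambda^{-\alpha}t^{-\lambda_0}$ to it. For $\lambda\ge t^{-1/2}$, \eqref{eq:V1} gives $A^\lambda_t(\mu,x)\ge ct^{-1/2}S_t\mu(x)$. As $t\downarrow0$, this tends to infinity uniformly on $|x-y|\le R\sqrt t$. We let $t\downarrow0$ and then $R\to\infty$.
\end{proof}

\section{Occupation Estimates near the Zero Set}\label{sec:occ}
Let $(X,g)$ be a super-Brownian motion with drift, with $X_0$ possibly random. We use two operations that preserve Definition~\ref{def:sol}.
\begin{itemize}
\item We may shift time by a bounded stopping time and condition on an event in its past. Thus every estimate below has a conditional version.
\item We may \emph{switch off the drift} at a stopping time $\sigma$. This means that, on an enlarged space, we continue after $\sigma$ with an ordinary super-Brownian motion started from $X_\sigma$, and replace $g$ by $g\one_{t<\sigma}$.
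\end{itemize}

The martingale problem extends in the usual way to smooth, rapidly decreasing, time-dependent test functions. By It\^o's formula, for $\lambda\in(0,\infty]$,
\begin{equation}\label{eq:ito}
e^{-A^\lambda_{t-s}(X_s,x)}+\int_0^se^{-A^\lambda_{t-u}(X_u,x)}\la g_u,V^\lambda_{t-u}(\cdot-x)\ra du,\qquad s<t,
\end{equation}
is a local martingale. For $\lambda<\infty$, continuity gives $A^\lambda_{t-s}(X_s,x)\to\lambda X_t(x)$ as $s\uparrow t$. Suppose that $\E\int_0^t\la|g_s|,V^\infty_{t-s}(\cdot-x)\ra ds<\infty$. Then
\begin{equation}\label{eq:laplace}
\E e^{-\lambda X_t(x)}=\E e^{-A^\lambda_t(X_0,x)}-\E\int_0^te^{-A^\lambda_{t-s}(X_s,x)}\la g_s,V^\lambda_{t-s}(\cdot-x)\ra ds
\end{equation}
for $\lambda<\infty$, and by dominated convergence also for $\lambda=\infty$. Subtracting the two cases gives
\begin{equation}\label{eq:Qid}
\E Q_0^\lambda(X_t,x)=\E Q_t^\lambda(X_0,x)+\E\int_0^t\la g_s,K^\lambda_{t-s}(X_s;x,\cdot)\ra ds .
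\end{equation}

Let $\phi$ be a weight at scale $r$ and $0<t\le r^2$. Put
\[
\Gamma_t(\phi)=\min\big(t^{-\alpha/2}\la1,\phi\ra,\ t^{-\lambda_0}\E\la X_0,\phi\ra\big)+\int_0^t(t-s)^{-\lambda_0}\,\E\la|g_s|,\phi\ra\,ds .
\]

\begin{lemma}\label{lem:krylov}
For all $\lambda>0$,
\begin{equation}\label{eq:small}
e^{-1}\E\la\one_{0<X_t\le1/\lambda},\phi\ra\le\E\la Q_0^\lambda(X_t,\cdot),\phi\ra\le C\lambda^{-\alpha}\Gamma_t(\phi).
\end{equation}
If $H\ge0$ is nonincreasing on $(0,\infty)$, with $H(0)=0$ and $I(H)<\infty$, then
\begin{equation}\label{eq:krylov}
\E\la H(X_t),\phi\ra\le C_H\Gamma_t(\phi).
\end{equation}
\end{lemma}
\begin{proof}
We may assume $\Gamma_t(\phi)<\infty$. By \eqref{eq:w1} and $\lambda_0>\frac12$, the identities \eqref{eq:laplace} and \eqref{eq:Qid} then hold for almost every $x$. We integrate \eqref{eq:Qid} against $\phi$ and use \eqref{eq:w2} and \eqref{eq:w3}. This gives \eqref{eq:small}.

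Next, \eqref{eq:laplace} with $\lambda=\infty$, the bound \eqref{eq:w1} and the trivial bound by $\la1,\phi\ra$ give $\E\la\one_{X_t>0},\phi\ra\le C\Gamma_t(\phi)$. Finally,
\[
H(u)\le H(1)\one_{u>0}+\sum_{j\ge0}H(2^{-j-1})\one_{0<u\le2^{-j}},
\]
and $\sum_jH(2^{-j-1})2^{-j\alpha}\le CI(H)$. This proves \eqref{eq:krylov}.
\end{proof}

From here until the end of Section~\ref{sec:csp} we fix $H$ as in Theorem~\ref{th:wp}. After replacing $H(u)$ by $1+h(0)+\frac2u\int_{u/2}^uH$, we may assume that $H$ is continuous on $(0,\infty)$ and that $H(\infty)\ge1\vee h(0)$. We set $H(0)=0$ and
\[
\cH=\{k\colon\R_+\to\R\text{ Borel}\ :\ 0\le k(0)\le H(\infty),\ \ |k|\le H\text{ on }(0,\infty)\}.
\]
Constants may now depend on $H$, but not on the choice of drift in $\cH$.

We will use the singular Gronwall lemma \cite[Lemma 7.1.1]{Henry} in the following form. Let $\gamma\in[0,1)$ and $t_0\le1$. If $u\ge0$ is integrable and $u(t)\le at^{-\gamma}+C\int_0^t(t-s)^{-\lambda_0}u(s)ds$ on $(0,t_0]$, then $u(t)\le C'at^{-\gamma}$ there, with $C'$ depending only on $C$ and $\gamma$.

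\begin{proposition}\label{prop:apriori}
Let $X$ be any weak solution with drift $h\in\cH$. Let $\phi$ be a weight at scale $r$, and let $s\ge0$ and $0<t\le r^2$. Then
\begin{align}
\E[\la H(X_{s+t}),\phi\ra\mid\cF_s]&\le Ct^{-\alpha/2}\la1,\phi\ra,\label{eq:kato}\\
\E[\la H(X_{s+t}),\phi\ra\mid\cF_s]&\le Ct^{-\lambda_0}\la X_s,\phi\ra\qquad\text{if }h(0)=0.\label{eq:linear}
\end{align}
\end{proposition}
\begin{proof}
It suffices to prove the bounds in expectation, for $s=0$ and random $X_0$. By monotone convergence we may replace $\phi$ by $\phi\wedge ne^{-|\cdot|/r}$, so we assume that $\phi$ decays exponentially.

Switch off the drift at the time $\sigma_m$ when $\int_0^t\la|h(X_s)|,\phi\ra ds$ reaches $m$. For the modified pair $(X,g)$, the function $u(t)=\E\la|g_t|,\phi\ra$ is integrable, and $|g|\le H(X)+h(0)$. By \eqref{eq:krylov} and Gronwall's lemma, $u(t)\le Ct^{-\alpha/2}\la1,\phi\ra$. If $h(0)=0$, we likewise get $u(t)\le Ct^{-\lambda_0}\E\la X_0,\phi\ra$. Inserting these bounds into \eqref{eq:krylov} proves the claim for the modified process. Since $\sigma_m\uparrow\infty$, the claim follows for $X$.
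\end{proof}

\section{Stability Estimates for Lipschitz Drifts}\label{sec:stab}
Throughout this section $k\in\cH$ is Lipschitz, with Lipschitz constant $L$. In particular $k$ is bounded. Weak solutions with drift $k$ exist by \cite[Theorem 2.6]{Shiga}. The functional $\Psi$ is always bounded and Lipschitz.

We first compare a general process with an Euler scheme. For $b\in\Ct$, let $T^b_t$ be the semigroup of super-Brownian motion with drift $b(x)-LX_t(x)$. For nonnegative $\psi\in\mathcal C_c^\infty(\R)$,
\begin{equation}\label{eq:Tb}
T_t^be^{-\la\cdot,\psi\ra}(\mu)=\exp\Big(-\la\mu,v_t\ra-\int_0^t\la b,v_s\ra ds\Big),\qquad\partial_tv=\tfrac12\Delta v-Lv-\tfrac12v^2,\quad v_0=\psi .
\end{equation}
By the branching property, the processes with data $(\mu,b)$ and $(\mu',b')$ can be built with a common summand with data $(\mu\wedge\mu',b\wedge b')$. Taking first moments of the other two summands gives
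\begin{equation}\label{eq:branch}
|T^b_t\Psi(\mu)-T^{b'}_t\Psi(\mu')|\le e^{t/2}\Lip(\Psi)\big(\|\mu-\mu'\|+t\|b-b'\|\big).
\end{equation}
Define $\cE_\delta\Psi(\mu)=T^{b(\mu)}_\delta\Psi(\mu)$, where $b(\mu)=k(\mu)+L\mu\ge0$. By \eqref{eq:branch}, $\Lip(\cE_\delta\Psi)\le e^{(2L+1)\delta}\Lip(\Psi)$.

\begin{lemma}\label{lem:euler}
Let $(X,g)$ be a super-Brownian motion with drift, with $X_0=f$ and $\E\int_0^1\|g_s\|ds<\infty$. For $0\le s<s+\delta\le1$ and an absolute constant $C$,
\begin{equation}\label{eq:euler}
|\E\Psi(X_{s+\delta})-\E\cE_\delta\Psi(X_s)|\le C\Lip(\Psi)\,\E\int_s^{s+\delta}\big(\|g_u-k(X_u)\|+2L\|X_u-X_s\|\big)du .
\end{equation}
Furthermore, weak solutions with drift $k$ are unique in law.
\end{lemma}
\begin{proof}
First let $\Psi$ be a finite linear combination of functionals $e^{-\la\cdot,\psi\ra}$ as in \eqref{eq:Tb}. Then $T_t^b\Psi$ has a functional derivative $DT^b_t\Psi(\mu)(y)$ that is continuous in $y$. By \eqref{eq:branch}, its modulus is at most $e^{t/2}\Lip(\Psi)\rho(y)$. Put $b=b(X_s)$. By It\^o's formula, the bounded process $u\mapsto T^b_{s+\delta-u}\Psi(X_u)$ has drift
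\[
\la g_u-b+LX_u,\ DT^b_{s+\delta-u}\Psi(X_u)\ra .
\]
This proves \eqref{eq:euler} for such $\Psi$.

A general $\Psi$ is reached from these by bounded pointwise limits, with Lipschitz constants at most $4\Lip(\Psi)$. To see this, take a nonnegative $\chi\in\mathcal C_c^\infty(\R)$ whose integer translates sum to one. Put $e_i=\chi(n\,\cdot-i)$ for $|i|\le n^2$, and $G(z)=\Psi(\sum_iz_ie_i)$ for $z_i\ge0$. Then $G((n\la\mu,e_i\ra)_i)\to\Psi(\mu)$ as $n\to\infty$, and $|\partial_iG|\le\Lip(\Psi)\|e_i\|$. Cut off and mollify $G$, and then approximate it in $\mathcal C^1$ by polynomials in the variables $e^{-z_i}$. This can be done while at most doubling the bounds on $\partial_iG$. Since $\sum_in\|e_i\|e_i\le2\rho$ for large $n$, the Lipschitz constants are as claimed. Thus \eqref{eq:euler} holds for all $\Psi$.

The Burkholder--Davis--Gundy inequality gives $\E\sup_{u\le1}\|X_u\|<\infty$. Hence, by continuity and dominated convergence,
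\begin{equation}\label{eq:modulus}
\E\int_0^1\|X_u-X_{\delta\lfloor u/\delta\rfloor}\|du\to0\qquad\text{as }\delta\downarrow0 .
\end{equation}
Now let $g=k(X)$, $t\le1$ and $\delta=t/n$. We sum \eqref{eq:euler} over $s=j\delta$, with $\cE_\delta^{n-j-1}\Psi$ in place of $\Psi$. This shows that $\E\Psi(X_t)=\lim_n\cE_{t/n}^n\Psi(f)$. The one-dimensional marginals up to time $1$ are therefore unique for every $f$. Uniqueness in law follows by the usual conditioning argument \cite[Theorem 4.4.2]{EK}.
\end{proof}

Let $P^k_t$ be the semigroup of the solution with drift $k$. The point of the next proposition is that its constant does not depend on $L$.

\begin{proposition}\label{prop:lip}
For $t\le1$, $\Lip(P_t^k\Psi)\le C\Lip(\Psi)$, where $C$ depends only on $H$.
\end{proposition}
\begin{proof}
\emph{Step 1: the coupling.} For $z,d_1,d_2\ge0$ put
\[
a_0=\max\big(k(z+d_1)\wedge k(z+d_2),\ k(z)\wedge0\big),\qquad a_i=k(z+d_i)-a_0,\quad i=1,2 .
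\]
These are bounded Lipschitz functions of $(z,d_1,d_2)$. We have $a_0\ge0$ when $z=0$, and $a_i\ge0$ when $d_i=0$.

Given $f^1,f^2\in\Ct$, consider three super-Brownian motions $Z,D^1,D^2$ with drifts $a_0,a_1,a_2$, evaluated at $(Z,D^1,D^2)$. They are driven by independent white noises and start from $Z_0=f^1\wedge f^2$ and $D_0^i=f^i-Z_0$. A weak solution of this system is obtained as in \cite[Theorem 2.6]{Shiga}, by approximating the square root with Lipschitz functions vanishing at zero. The sign conditions above make each component of the approximations nonnegative, by the scalar comparison theorem.

Then $X^i=Z+D^i$ is a weak solution with drift $k$ and initial value $f^i$, with respect to the joint filtration. Let $g^i$ denote the drift of $D^i$. Note that $|a_0|\le|k(z+d_1)\wedge k(z+d_2)|$, and that $a_1=a_2=0$ when $d_1=d_2=0$. Since $H$ is nonincreasing and at least $1$ on $(0,\infty)$,
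\begin{equation}\label{eq:gbound}
\begin{split}
|g^1|+|g^2|&\le C\big(1+H(X^1)+H(X^2)\big)\one_{D^1+D^2>0}\\
&\le C\big(H(D^1)+H(D^2)+H(X^1)\one_{D^2>0}+H(X^2)\one_{D^1>0}\big).
\end{split}
\end{equation}
Let $u(t)=\E(\|g^1_t\|+\|g^2_t\|)$, which is a bounded function, and put
\[
U(t)=t^{-\lambda_0}\|f^1-f^2\|+\int_0^t(t-s)^{-\lambda_0}u(s)ds .
\]
By \eqref{eq:krylov}, $\E\|H(D^i_t)\|\le CU(t)$.

\emph{Step 2: the mixed terms.} Fix $t$, $x$ and $\lambda<\infty$. By \eqref{eq:ito} for $D^2$,
\[
1-e^{-\lambda D^2_t(x)}\le A^\infty_t(D_0^2,x)+\int_0^t\la|g^2_s|,V^\infty_{t-s}(\cdot-x)\ra ds+N_t ,
\]
where $N$ is a bounded martingale with $N_0=0$. It is a stochastic integral against the noise of $D^2$, so it is orthogonal to the martingales of $X^1$. Hence, for small $\eps>0$, $X^1$ is still a weak solution with drift $k$ under the measure $(1+\eps N_t)\bbP$. By Lemma~\ref{lem:euler} its law is unchanged. This means that $\E[N_t\mid X^1]=0$.

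Multiply the last display by $H(X^1_t(x))\wedge n$, take expectations, and let $n,\lambda\to\infty$. We obtain
\[
\E\big[H(X^1_t(x))\one_{D^2_t(x)>0}\big]\le\E\Big[H(X^1_t(x))\Big(A^\infty_t(D_0^2,x)+\int_0^t\la|g^2_s|,V^\infty_{t-s}(\cdot-x)\ra ds\Big)\Big].
\]
For $v=t-s$ we have $V_v^\infty(y-x)\rho(x)\le Cv^{-1}\rho(y)e^{-|x-y|/\sqrt v}$. Thus \eqref{eq:kato}, at scale $\sqrt v$, gives
\[
\E\big[\la H(X^1_t),V^\infty_{t-s}(y-\cdot)\rho\ra\mid\cF_s\big]\le C(t-s)^{-\lambda_0}\rho(y).
\]
The last two displays yield $\E\|H(X^1_t)\one_{D^2_t>0}\|\le CU(t)$. The other mixed term is symmetric.

\emph{Step 3: conclusion.} By \eqref{eq:gbound}, $u\le CU$. Gronwall's lemma gives $u(t)\le Ct^{-\lambda_0}\|f^1-f^2\|$. Therefore
\[
\E\|X_t^1-X_t^2\|\le\E\|D^1_t+D^2_t\|\le e^{t/2}\Big(\|f^1-f^2\|+\int_0^tu(s)ds\Big)\le C\|f^1-f^2\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:stab}
Let $(X,g)$ be as in Lemma~\ref{lem:euler}. For $t\le1$,
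\[
|\E\Psi(X_t)-P^k_t\Psi(f)|\le C\Lip(\Psi)\,\E\int_0^t\|g_s-k(X_s)\|ds,
\]
where $C$ depends only on $H$.
\end{proposition}
\begin{proof}
Let $Y$ be the solution with drift $k$ started from $\mu$. The mild form and the It\^o isometry give, for $u\le\delta\le1$,
\[
\E\|Y_u-\mu\|\le\omega_\delta(\mu):=\sup_{v\le\delta}\|S_v\mu-\mu\|+C_k\delta^{1/4}(1+\|\mu\|).
\]
Applying \eqref{eq:euler} to $Y$, we find $|P^k_\delta\Psi(\mu)-\cE_\delta\Psi(\mu)|\le CL\delta\Lip(\Psi)\omega_\delta(\mu)$.

Let $\delta=t/n$ and $\Psi_j=P^k_{t-j\delta}\Psi$. Then
\[
\E\Psi(X_t)-P_t^k\Psi(f)=\sum_{j=1}^n\E\big[\Psi_j(X_{j\delta})-P^k_\delta\Psi_j(X_{(j-1)\delta})\big].
\]
In each term, add and subtract $\cE_\delta\Psi_j(X_{(j-1)\delta})$. By \eqref{eq:euler} and Proposition~\ref{prop:lip}, the modulus of the sum is at most
\[
C\Lip(\Psi)\,\E\Big[\int_0^t\|g_s-k(X_s)\|ds+L\int_0^t\|X_s-X_{\delta\lfloor s/\delta\rfloor}\|ds+L\sup_{s\le1}\omega_\delta(X_s)\Big].
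\]
As $n\to\infty$, the second term vanishes by \eqref{eq:modulus}. The third vanishes by dominated convergence, since $\{X_s\colon s\le1\}$ is almost surely compact for $\|\cdot\|$.
\end{proof}

\section{Proof of Theorem~\ref{th:wp}}\label{sec:wp}
We need three more lemmas.

\begin{lemma}\label{lem:class}
If $\mathcal K\subset\cH$ contains the Lipschitz members of $\cH$ and is closed under pointwise limits of sequences, then $\mathcal K=\cH$. Consequently, if $\nu$ is a finite measure on $\R_+$ with $\int H\,d\nu<\infty$, the Lipschitz members are dense in $\cH$ for the norm of $L^1(\nu)$.
\end{lemma}
\begin{proof}
For a Borel function $\varphi$, let $\bar\varphi\in\cH$ be obtained by projecting $\varphi(0)$ onto $[0,H(\infty)]$ and $\varphi(u)$ onto $[-H(u),H(u)]$ for $u>0$. If $\varphi$ is continuous, then $\bar\varphi$ is continuous on $(0,\infty)$, and it is a pointwise limit of piecewise linear members of $\cH$. Thus $\{\varphi\colon\bar\varphi\in\mathcal K\}$ contains the continuous functions. It is closed under pointwise limits, so it contains all Borel functions. The second assertion follows from the first by dominated convergence.
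\end{proof}

\begin{lemma}\label{lem:tight}
The laws of all weak solutions with drift in $\cH$, and with initial value in a given compact subset of $\Ct$, are tight in $\mathcal C(\R_+,\Ct)$. For all $p,T,\eps>0$, the quantity $e^{-\eps|x|}\E X_t(x)^p$ is bounded uniformly over these solutions, $t\le T$ and $x\in\R$.
\end{lemma}
\begin{proof}
Let $g=h(X)$ and $r\le1$, and put $J=\int_s^{s+r^2}\la|g_u|,e^{-|\cdot-x|/r}\ra du$. By \eqref{eq:kato}, the part of this integral after any time $u$ has $\cF_u$-conditional mean at most $Cr^{3-\alpha}$. Khasminskii's argument, that is, expanding $J^p$ and conditioning successively, gives $\E J^p\le p!\,(Cr^{3-\alpha})^p$ for integers $p\ge1$.

Let $B_t=\int_0^tS_{t-s}g_s\,ds$ and $d=|x-x'|+|t-t'|^{1/2}\le1$. Split the integral into the pieces $t-s\in[r^2/4,r^2]$ for dyadic $r\le1$, and pieces of length at most one when $t-s>1$. On the piece of scale $r$, $p_{t-s}(x-y)\le Cr^{-1}e^{-|x-y|/r}$. If $r\ge4d$, replacing $(t,x)$ by $(t',x')$ changes this kernel by at most $Cdr^{-2}e^{-|x-y|/r}$. Hence, for $t,t'\le T$, the variables $B_t(x)$ are bounded in $L^p(\bbP)$, and
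\[
\big(\E|B_t(x)-B_{t'}(x')|^p\big)^{1/p}\le C_{p,T}\Big(d^{2-\alpha}+d\sum_rr^{1-\alpha}\Big)\le C_{p,T}\,d .
\]
The process $X$ is the sum of $S_tf$, $B$ and the stochastic convolution of $\sqrt X$. The moment bound and the usual increment bounds for the stochastic convolution now follow from the Burkholder--Davis--Gundy and Gronwall inequalities. Tightness follows from the Kolmogorov criterion in $\mathcal C(\R_+,\Ct)$; see \cite[Section 6]{Shiga}.
\end{proof}

For a Borel function $\psi$ on $\R_+$ with $|\psi|\le1$, let $\Pi_\eps\psi(\mu,x)$ be the expectation of $\psi(Y_\eps(x))$, where $Y$ is super-Brownian motion without drift started from $\mu$.

\begin{lemma}\label{lem:tv}
We have $|\Pi_\eps\psi(\mu,x)-\Pi_\eps\psi(\mu',x)|\le2A^\infty_\eps(|\mu-\mu'|,x)$. For every super-Brownian motion with drift $(X,g)$,
\[
|\E\psi(X_{t+\eps}(x))-\E\Pi_\eps\psi(X_t,x)|\le2\E\int_0^\eps\la|g_{t+s}|,V^\infty_{\eps-s}(\cdot-x)\ra ds .
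\]
\end{lemma}
\begin{proof}
The first bound follows from the branching property, since $\bbP(Y_\eps(x)>0)\le A^\infty_\eps(Y_0,x)$.

Let $\psi$ be a linear combination of the functions $e^{-\lambda u}$, $0\le\lambda<\infty$. By the first bound, the functional derivative of $\Pi_{\eps-s}\psi(\cdot,x)$ has modulus at most $2V^\infty_{\eps-s}(\cdot-x)$. The second bound then follows from \eqref{eq:laplace}. Such $\psi$ are uniformly dense in $\mathcal C([0,\infty])$. We have therefore bounded the total variation distance between two laws on $\R_+$, and the bound holds for all Borel $\psi$ with $|\psi|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wp}]
Fix $T\ge1$. Define the occupation measure of a process $X$ by $\nu(\psi)=\E\int_0^T\la\psi(X_t),\rho\ra dt$. For every weak solution with drift in $\cH$, \eqref{eq:kato} and \eqref{eq:small} give
\begin{equation}\label{eq:nu}
\nu(H)\le C_T,\qquad\nu((0,a])\le C_Ta^\alpha .
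\end{equation}

\emph{Uniqueness.} Let $X,X'$ be weak solutions with drift $h$, initial values $f,f'$ and occupation measures $\nu,\nu'$. By Propositions~\ref{prop:lip} and~\ref{prop:stab}, for $t\le1$ and every Lipschitz $k\in\cH$,
\[
|\E\Psi(X_t)-\E\Psi(X'_t)|\le C\Lip(\Psi)\big(\|f-f'\|+(\nu+\nu')(|h-k|)\big).
\]
By Lemma~\ref{lem:class}, the last term can be made arbitrarily small. This proves \eqref{eq:lipthm} for $t\le1$. Taking $f=f'$ gives uniqueness of the one-dimensional marginals, and hence uniqueness in law.

\emph{Existence.} Fix $f$. By Lemma~\ref{lem:class}, it suffices to show that the set of drifts in $\cH$ that admit a solution is closed under pointwise limits. Let $X^n$ be a solution with drift $h_n\in\cH$, and let $h_n\to h$ pointwise. By Lemma~\ref{lem:tight} and Skorokhod's theorem, we may assume that $X^n\to X$ almost surely along a subsequence. Let $\nu_n,\nu$ be the occupation measures.

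We claim that $\nu_n\to\nu$ in total variation. Put $\nu_n^\eps(\psi)=\E\int_0^T\la\Pi_\eps\psi(X^n_t,\cdot),\rho\ra dt$. The second bound of Lemma~\ref{lem:tv}, together with \eqref{eq:w1} and \eqref{eq:kato}, shows that $\nu_n^\eps$ is within $C_T\sqrt\eps$ of $\nu_n$ in total variation. For fixed $\eps$, the first bound and bounded convergence show that $\nu_n^\eps$ converges in total variation. Hence $(\nu_n)$ is Cauchy in total variation. Its weak limit is $\nu$, which proves the claim.

By \eqref{eq:nu}, $\int_{(0,a]}H\,d\nu_n\to0$ as $a\downarrow0$, uniformly in $n$. Outside $(0,a]$ the members of $\cH$ are uniformly bounded. Therefore $\nu(H)<\infty$, and $\nu_n(|h_n-k|)\to\nu(|h-k|)$ for every Lipschitz $k\in\cH$. Since $k(X^n)\to k(X)$ boundedly,
\[
\limsup_{n\to\infty}\E\int_0^T\|h_n(X^n_t)-h(X_t)\|dt\le2\nu(|h-k|).
\]
By Lemma~\ref{lem:class}, the left side is zero. Thus $M^n_t(\psi)\to M_t(\psi)$ in probability for $\psi\in\mathcal C_c^\infty(\R)$. The moments of $M^n_t(\psi)$ are bounded by Lemma~\ref{lem:tight}, so the martingale problem passes to the limit. The integrability of $h(X)$ required in Definition~\ref{def:sol} follows from \eqref{eq:kato} and Fatou's lemma, since $H$ is lower semicontinuous on $\R_+$. Hence $X$ is a weak solution with drift $h$.

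The strong Markov property follows from well-posedness \cite[Theorem 4.4.2]{EK}, and iteration gives \eqref{eq:lipthm} for all $t$. Finally, \eqref{eq:lipthm} and Lemma~\ref{lem:tight} show that the law of $X_t$ on $\Ct$ depends continuously on $f$.
\end{proof}

\section{Compact Support -- Proof of Theorem~\ref{th:csp}}\label{sec:csp}
We follow Iscoe \cite{Iscoe} in testing the solution against a function that blows up like the inverse square of the distance to a point. We build this function from dyadic pieces, so that \eqref{eq:linear} can be applied to each piece at its own scale.

\begin{proof}[Proof of Theorem~\ref{th:csp}]
Let $\phi$ be a weight at scale $1$. We have $\E X_t\le S_tf+\int_0^tS_{t-s}\E H(X_s)ds$. Using this and \eqref{eq:linear} on successive unit time intervals gives
\begin{equation}\label{eq:mass}
\sup_{t\le T}\E\la X_t,\phi\ra+\E\int_0^T\la H(X_t),\phi\ra dt\le C_T\la f,\phi\ra .
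\end{equation}
The case $\phi=1$ shows that the martingale problem extends to bounded test functions with two bounded continuous derivatives.

Let $\chi(x)=(1+e^{-x})^{-1}$. Then $|\chi'|,|\chi''|\le\chi$ and $\chi(2x)\le2\chi(x)^2$. Put $x_0=R_0+r$ and $\phi_j(x)=\chi(2^j(x-x_0))$, which is a weight at scale $2^{-j}$. For a constant $\kappa$ to be chosen, let
\[
\psi_n=\kappa\sum_{j=0}^n4^j\phi_j,\qquad\sigma=T\wedge\inf\{t\colon\la X_t,\psi_n\ra\ge1\},\qquad m_j=\E\int_0^\sigma\la X_t,\phi_j\ra dt<\infty .
\]
With $\delta=4^{-j}$, \eqref{eq:linear} gives
\[
\E\int_0^\sigma\la H(X_t),\phi_j\ra dt\le\E\int_0^\delta\la H(X_t),\phi_j\ra dt+\E\int_0^\sigma\la H(X_{t+\delta}),\phi_j\ra dt\le C\la f,\phi_j\ra+C4^jm_j .
\]
The process $1-e^{-\la X_t,\psi_n\ra}$ has drift
\[
e^{-\la X_t,\psi_n\ra}\Big(\tfrac12\la X_t,\psi_n''\ra+\la h(X_t),\psi_n\ra-\tfrac12\la X_t,\psi_n^2\ra\Big).
\]
Before $\sigma$ the exponential factor lies in $[e^{-1},1]$. Also $\psi_n^2\ge\frac12\kappa^2\sum_{j\le n}16^j\phi_{j+1}$. Hence
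\[
(1-e^{-1})\,\bbP\Big(\sup_{t\le T}\la X_t,\psi_n\ra\ge1\Big)\le C\la f,\psi_n\ra+C\kappa\sum_{j=0}^n16^jm_j-\frac{\kappa^2}{4e}\sum_{j=0}^n16^jm_{j+1}.
\]
Choose $\kappa=64eC$. The last sum then absorbs all terms with $j\ge1$ in the preceding sum. By \eqref{eq:mass}, $m_0\le C_T\la f,\phi_0\ra$. Since $r\ge1$, we have $\psi_n\le Ce^{-r}$ on the support of $f$. Thus the probability above is at most $C_T\la f,1\ra e^{-r}$, uniformly in $n$.

Since $\psi_n\uparrow\infty$ on $(x_0,\infty)$, the same bound holds for the probability that $X_t(x)>0$ for some $t\le T$ and $x>x_0$. The left half-line is treated in the same way.
\end{proof}

\section{Proof of Theorem~\ref{th:sharp} and Corollary~\ref{cor:iff}}\label{sec:sharp}
In this section $H\ge0$ is nonincreasing on $(0,1]$, equal to zero elsewhere on $\R_+$, and $I(H)=\infty$. We abbreviate $A_\eps=A^\infty_\eps(X_t,x)$. For a stopping time $\sigma$ and a random field $\Phi$, we write
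\[
\E^\sigma[\Phi]=\E\int_0^\sigma\int_\R\Phi(t,x)\rho(x)\,dx\,dt .
\]
If $g\ge0$, the first term in \eqref{eq:ito} is a bounded supermartingale. Consequently, for $\lambda\in(0,\infty]$,
\begin{equation}\label{eq:super}
\E[e^{-\lambda X_{t+\eps}(x)}\mid\cF_t]\le e^{-A^\lambda_\eps(X_t,x)},\qquad\E[e^{-A^\infty_\eps(X_{t+\eps},x)}\mid\cF_t]\le e^{-A^\infty_{2\eps}(X_t,x)}.
\end{equation}

\begin{proposition}\label{prop:dichotomy}
Let $(X,g)$ be a super-Brownian motion with drift such that $g\ge0$, and $g=0$ on $\{X=0\}$. Let $\sigma$ be a bounded stopping time with $\E^\sigma[g+H(X)]<\infty$. Then almost surely, for almost every $t<\sigma$, either $X_t\equiv0$ or $X_t>0$ almost everywhere.
\end{proposition}
\begin{proof}
Switch off the drift at $\sigma$. Put $n(\lambda)=\E^\sigma[Q_0^\lambda(X_t,x)]$ and $m(a)=\E^\sigma[\one_{0<X\le a}]$.

\emph{Step 1: $\liminf_{\lambda\to\infty}\lambda^\alpha n(\lambda)=0$.} By \eqref{eq:small} on unit time intervals, $m(a)\le Ca^\alpha$ for all $a>0$. Hence, for every $R>0$,
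\[
n(\lambda)=\int_0^\infty e^{-u}m(u/\lambda)du\le m(R/\lambda)+C\lambda^{-\alpha}\int_R^\infty e^{-u}u^\alpha du .
\]
If the lower limit were positive, a large $R$ would give $m(a)\ge ca^\alpha$ for all small $a$. Since $H$ is nonincreasing and $I(H)=\infty$, the layer cake formula would then give $\E^\sigma[H(X)]=\int H\,dm=\infty$. This contradicts the assumption.

\emph{Step 2: $\E^\sigma[A_\eps e^{-A_\eps}]=o(\sqrt\eps)$ as $\eps\downarrow0$.} Apply \eqref{eq:Qid} on the time interval $[t,t+\eps]$ and on the event $\{t<\sigma\}$. This is allowed for almost every $(t,x)$, by \eqref{eq:w1}. Integrating against $\rho(x)\,dx\,dt$ gives
\[
\begin{split}
\E^\sigma[Q^\lambda_\eps(X_t,x)]\le{}&n(\lambda)+\E\int_\sigma^{\sigma+\eps}\la Q_0^\lambda(X_t,\cdot),\rho\ra dt\\
&+\int_0^\eps\E\int_0^\sigma\!\int_\R g_s(y)\la|K_u^\lambda(X_s;\cdot,y)|,\rho\ra\,dy\,ds\,du .
\end{split}
\]
For $\lambda\sqrt\eps\ge1$, the second inequality in \eqref{eq:global} gives $Q^\lambda_\eps(X_t,x)\ge c(\lambda\sqrt\eps)^{-\alpha}A_\eps e^{-A_\eps}$. There is no drift after $\sigma$, so by \eqref{eq:small} the second term on the right is at most $C\lambda^{-\alpha}\eps^{1-\alpha/2}$.

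Multiply by $\lambda^\alpha$ and let $\lambda\to\infty$ along a sequence from Step~1. In the last term, \eqref{eq:w3} justifies the reverse Fatou lemma. Moreover, $g_s(y)>0$ implies $X_s(y)>0$. Thus \eqref{eq:w4} and dominated convergence show that the upper limit of this term is at most $\int_0^\eps u^{-\lambda_0}\eta(u)du$, for a bounded function $\eta$ with $\eta(0+)=0$. We arrive at
\[
c\,\eps^{-\alpha/2}\E^\sigma[A_\eps e^{-A_\eps}]\le C\eps^{1-\alpha/2}+o(\eps^{1-\lambda_0}).
\]
Since $1-\lambda_0+\alpha/2=1/2$, the claim follows.

\emph{Step 3: $\liminf_{u\downarrow0}\E^\sigma[|\partial_xe^{-A_u}|]=0$.} With $y=x/\sqrt u$ we have
\[
u\,\partial_uV^\infty_u(x)=u^{-1}\big(\tfrac12|yF'(y)|-F(y)\big),\qquad\sqrt u\,|\partial_xV^\infty_u(x)|=u^{-1}|F'(y)| .
\]
Since $F'/F$ is bounded on $[-2,2]$, we have $|F'|\le\frac12|yF'|+CF$. Hence $\sqrt u\,|\partial_xA_u|\le u\,\partial_uA_u+CA_u$. Multiplying by $u^{-1}e^{-A_u}$ and integrating gives
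\[
\int_\eps^{2\eps}|\partial_xe^{-A_u}|\frac{du}{\sqrt u}\le e^{-A_\eps}-e^{-A_{2\eps}}+C\int_\eps^{2\eps}A_ue^{-A_u}\frac{du}u .
\]
By \eqref{eq:super}, $\E^\sigma[e^{-A_\eps}]\le\E^\sigma[e^{-A_{2\eps}}]+C\eps$. Together with Step~2, this shows that $\E^\sigma$ of the left side is $o(\sqrt\eps)$, which proves the claim.

\emph{Step 4: conclusion.} Choose $u_j\downarrow0$ such that $\la|\partial_xe^{-A_{u_j}}|,\rho\ra\to0$ for almost every $(\omega,t)$ with $t<\sigma$. If $X_t(x_0)>0$ for some $x_0$, then $A^\infty_u(X_t,x_0)\to\infty$ as $u\downarrow0$. Hence, for almost every such $(\omega,t)$ with $X_t\not\equiv0$, we have $e^{-A_{u_j}}\to0$ at \emph{every} $x$. By \eqref{eq:super},
\[
\E^\sigma\big[\one_{X_t\not\equiv0}\one_{X_{t+u_j}(x)=0}\big]\le\E^\sigma\big[\one_{X_t\not\equiv0}\,e^{-A_{u_j}}\big]\to0 .
\]
Translations in $t$ are continuous in $L^1$, so $\E^\sigma[\one_{X_t\not\equiv0}\one_{X_t(x)=0}]=0$.
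\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}(i)]
Apply Proposition~\ref{prop:dichotomy} with $\sigma=n\wedge\inf\{t\colon\int_0^t\|h(X_s)\|ds\ge n\}$, and let $n\to\infty$. It follows that $X>0$ almost everywhere before the time $\zeta=\inf\{t\colon X_t\equiv0\}$.

There are constants such that $h(u)\ge c-Cu$ for all $u>0$. Let $Y_t=\la X_t,\rho(\cdot/R)\ra$ with $R\ge1$. Before $\zeta$, the drift of $Y$ is at least $cR-CY$, and its quadratic variation grows at rate at most $Y$. Take $cR\ge\frac12$. Then, on $[0,\zeta)$, $\log Y_t+Ct$ is the sum of a continuous local martingale and a nondecreasing process. Such a process cannot tend to $-\infty$, so $\zeta=\infty$ almost surely.

Finally, the drift of $e^{-Y}$ is at most $-cRe^{-Y}+C$. Thus $\E e^{-Y_1}\le e^{-cR}+C/(cR)$, which is at most $\frac12$ for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}(ii)]
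Suppose that a solution $X$ exists. By (i), it is positive almost everywhere. We may assume that $f$ vanishes near the origin. Passing to $r^{-1}X_{r^2t}(rx)$ with $r$ small, we may also assume that
\[
h(u)\le\theta(1+u^{-\beta}),\qquad\|f\|\le\theta,
\]
where $\theta\in(0,1)$ is as small as we wish. The constants below do not depend on $\theta$.

Let $\sigma=1\wedge\inf\{t\colon\int_0^t\|h(X_s)\|ds\ge1\}$, and switch off the drift at $\sigma$. Put $G=\E^\sigma[h(X)]\le1$. Apply \eqref{eq:laplace} with $\lambda=\infty$ on $[t,t+\eps]$ and on the event $\{t<\sigma\}$. Since $X>0$ almost everywhere before $\sigma$, \eqref{eq:w1} gives
\begin{equation}\label{eq:peps}
\E^\sigma[e^{-A_\eps}]\le\E^\sigma[\one_{X_{t+\eps}(x)=0}]+C\sqrt\eps\,G\le C\sqrt\eps .
\end{equation}

We now convert this into a bound on small values of $X$. Fix $\gamma\in(\beta,1)$. For large $\lambda$, set $\sqrt\eps=\lambda^{-\gamma}$, $l=\lambda\sqrt\eps=\lambda^{1-\gamma}$ and $\eta=Cl^{-\alpha/2}<1$. Let $B$ be the part of $A_\eps$ that comes from $|y-x|>l^{\alpha/2}\sqrt\eps$. By \eqref{eq:global}, $A^\lambda_\eps(X_t,x)\ge(1-\eta)A_\eps-B$. Distinguishing the cases $A_\eps\le1/\eta$ and $A_\eps>1/\eta$, we get
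\[
e^{-A^\lambda_\eps(X_t,x)}\le e^{-(1-\eta)A_\eps}+B\le e^{1-A_\eps}+e^{1-1/\eta}+B .
\]
Since $\sup_{t\le1}\E\|X_t\|\le C$, we have $\E^\sigma[B]\le C\eps^{-1/2}e^{-l^\alpha/4}$. Therefore \eqref{eq:super} and \eqref{eq:peps} yield
\[
\E^\sigma[e^{-\lambda X}]\le C\eps+\E^\sigma[e^{-A^\lambda_\eps(X_t,x)}]\le C\lambda^{-\gamma}.
\]
As $\gamma>\beta$, it follows that $\E^\sigma[X^{-\beta}]\le C$. Hence $G\le C\theta$, and $\bbP(\sigma<1)\le G\le C\theta$.

On the other hand, \eqref{eq:krylov} for the function $\one_{u>0}$ gives
\[
\la1,\rho\ra\,\bbP(\sigma=1)\le\E\int_0^1\la\one_{X_t>0},\rho\ra dt\le C(\|f\|+G)\le C\theta .
\]
For small $\theta$ the two bounds contradict each other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If (a) holds, then (b) and (c) follow from Theorems~\ref{th:wp} and~\ref{th:csp}. If (a) fails, Theorem~\ref{th:sharp}(i) excludes (c). It also excludes (b). Indeed, under (b) the solution started from $0$ is identically zero. The solutions started from $f/n$, with $f\ne0$, would then satisfy $\E\exp(-\la X_1,\rho(\cdot/R)\ra)\to1$, contrary to Theorem~\ref{th:sharp}(i). The last assertion follows from Theorem~\ref{th:wp} and Theorem~\ref{th:sharp}(ii).
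\end{proof}

\section{Absolute Continuity -- Proof of Theorem~\ref{th:gir}}\label{sec:gir}
Let $\bbP^h$ and $\bbP^0$ be the two laws on path space. Put $w(u)=u^{-1}h(u)^2\one_{u>0}$ and $J_t=\int_0^t\la w(X_s),1\ra ds$. The integral in Theorem~\ref{th:gir} is $I(w)$.

\begin{proof}[Proof of Theorem~\ref{th:gir}]
Suppose that $I(w)<\infty$. We can then choose $H$ in Section~\ref{sec:occ} so that it dominates both $h$ and $w$. By \eqref{eq:mass}, $J_T<\infty$ almost surely under both laws. Let $\sigma_n=T\wedge\inf\{t\colon J_t>n\}$. Girsanov's theorem gives a measure, equivalent to $\bbP^0$, under which $X$ has drift $h$ up to $\sigma_n$. Continue the process after $\sigma_n$ with the solution from Theorem~\ref{th:wp}. By uniqueness, this measure and $\bbP^h$ give the same law to the path stopped at $\sigma_n$. Under both laws, $\sigma_n=T$ for all large $n$, almost surely. Hence the laws are equivalent on $[0,T]$.

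Suppose now that $I(w)=\infty$. Under either law, apply Proposition~\ref{prop:dichotomy} with $H=w\one_{(0,1]}$ and
\[
\sigma=T\wedge\inf\Big\{t\colon\int_0^t\|h(X_s)+w(X_s)\|ds>1\Big\}.
\]
For small $t$, $X_t$ is nonzero by continuity and compactly supported by Theorem~\ref{th:csp}. Therefore $\sigma=0$ almost surely. It follows that $J_T=\infty$ almost surely under both laws.

Let $J^n=\int_0^T\la w(X_s)\one_{X_s>1/n},1\ra ds$. Under both laws, $J^n$ is finite and $J^n\uparrow\infty$. Let $L^n$ be the integral over $[0,T]\times\R$ of the bounded field $X^{-1}h(X)\one_{X>1/n}$ against $d_tX-\frac12\Delta X\,dt$. By \eqref{eq:mass}, the measure $(X+h(X))\,dx\,dt\,d(\bbP^0+\bbP^h)$ is finite. Approximating the integrand by elementary predictable fields in $L^2$ of this measure, we obtain a single functional of the path that is a version of $L^n$ under both laws.

Under $\bbP^0$, $L^n$ is the terminal value of a continuous local martingale with total quadratic variation $J^n$. Under $\bbP^h$, the same is true of $L^n-J^n$. We write these martingales as time-changed Brownian motions and use the law of large numbers for Brownian motion. Then $L^n/J^n\to0$ in $\bbP^0$-probability, while $L^n/J^n\to1$ in $\bbP^h$-probability. Hence the two laws are mutually singular.
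\end{proof}

\end{document}
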